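\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathrsfs,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\pl}{\mathfrak{p}}
\DeclareMathOperator{\ad}{ad}
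\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title[Hybrid Subconvexity Below the Exponent $3/5$]{Hybrid Subconvexity Below the Exponent $3/5$ for Twisted Selfdual $\GL_3$ $L$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a selfdual Hecke--Maa\ss{} cusp form for $\SL_3(\Z)$. We prove that $L(1/2+it,F\otimes\chi)\ll (q(|t|+1))^{31/52+\e}$ for every primitive Dirichlet character $\chi$ of any conductor $q$, and we obtain the exponent $31/26$ for the related $\GL_3\times\GL_2$ central values. Ganguly, Humphries, Lin, and Nunes had obtained the exponent $5/8$ for prime $q$, and $3/5$ when $q$ factorises favourably.

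The new input is the bound $(qT)^{18/13+\e}$ for the hybrid second moment of the twists of a $\GL_3$ $L$-function by the characters of a single modulus. To prove it, we show that a $\GL_3$ exponential sum has almost all of its $L^2$-mass at points with many rational approximations whose denominators have a prime factor of a prescribed size. We then prove a large sieve inequality for Kloosterman sums to such moduli.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hybrid Subconvex Bounds}

Our main theorem bounds twists of a selfdual $\GL_3$ $L$-function uniformly in the conductor and the archimedean parameter, with no condition on how the conductor factorises.

\begin{theorem}
\label{thm:sub}
Let $F$ be a selfdual Hecke--Maa\ss{} cusp form for $\SL_3(\Z)$, and let $\chi$ be a primitive Dirichlet character of any conductor $q\geq1$.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
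\item For every $t\in\R$,
\[L\left(\frac12+it,F\otimes\chi\right)\ll_{F,\e}(q(|t|+1))^{\frac{31}{52}+\e}.\]
\item If $f$ is a weight $0$ Hecke--Maa\ss{} newform of level $q^2$ with principal nebentypus and spectral parameter $t_f$, and the level of $f\otimes\overline{\chi}$ divides $q$, then
\[L\left(\frac12,F\otimes f\right)\ll_{F,\e}(q(|t_f|+1))^{\frac{31}{26}+\e}.\]
\item If $f$ is a holomorphic newform of level $q^2$ with principal nebentypus and weight $k_f$, and the level of $f\otimes\overline{\chi}$ divides $q$, then
\[L\left(\frac12,F\otimes f\right)\ll_{F,\e}(qk_f)^{\frac{31}{26}+\e}.\]
\end{enumerate}
More precisely, let $T$ denote $|t|+1$, $|t_f|+1$, or $k_f$ respectively, and let $q_1\mid q$ with $(q_1,q/q_1)=1$. Then $|L(1/2+it,F\otimes\chi)|^2$ and $L(1/2,F\otimes f)$ are
\begin{equation}
\label{eqn:precise}
\ll_{F,\e}(qT)^{\e}\left((qT)^{\frac{36}{31}}+\frac{q^2T}{q_1}+qTq_1^{\frac{5}{26}}\right).
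\end{equation}
\end{theorem}

The three numbered bounds follow from \eqref{eqn:precise} with $q_1=q$. Ganguly, Humphries, Lin, and Nunes \cite[Theorem 1.1]{GHLN24} proved \eqref{eqn:precise} with $6/5$ and $1/4$ in place of $36/31$ and $5/26$. For prime $q$ and bounded $t$, their exponent for $L(1/2+it,F\otimes\chi)$ is $5/8$, and it is never smaller than $3/5$. Since $31/52=3/5-1/260$, Theorem \ref{thm:sub} improves their theorem by a power of $qT$ in every range. When $q_1$ can be chosen with $q^{26/31}T^{-5/31}\leq q_1\leq(qT)^{26/31}$, our exponent drops further to $18/31$.

Theorem \ref{thm:sub} is deduced from a first moment bound. Let $q_1,q_2$ be coprime, let $\chi_1$ be a primitive character modulo $q_1$, and define
\[\MM(T,U)\coloneqq\sum_f\frac{L(\frac12,F\otimes f\otimes\chi_1)}{L(1,\ad f)}+\sum_{\psi_1,\psi_2}\ \int\limits_{T-U\leq|t|\leq T+U}\left|\frac{L(\frac12+it,F\otimes\psi_1\chi_1)}{L(1+2it,\psi_1\overline{\psi_2})}\right|^2dt.\]
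The first sum runs over weight $0$ Hecke--Maa\ss{} newforms and holomorphic newforms of level dividing $q_1q_2$ and nebentypus $\overline{\chi_1}^2$ for which $|t_f|$ or $k_f$ lies in $[T-U,T+U]$. The second runs over pairs of primitive characters such that $\psi_1\psi_2\chi_1^2$ is principal and the product of the two conductors divides $q_1q_2$. All terms are nonnegative \cite{Lap03}.

\begin{theorem}
\label{thm:first}
Let $F$ be a selfdual Hecke--Maa\ss{} cusp form for $\SL_3(\Z)$. For $1\leq U\leq T$,
\[\MM(T,U)\ll_{F,\e}(q_1q_2T)^{\e}\left(q_1q_2TU+\frac{(q_1T)^{31/26}q_2^{1/2}}{U^{5/26}}\right).\]
\end{theorem}

\subsection{The Second Moment of Twisted \texorpdfstring{$\GL_3$}{GL3} \texorpdfstring{$L$}{L}-Functions}

\subsubsection{A Saving over the Large Sieve}

The spectral reciprocity formula of \cite{GHLN24} reduces Theorem \ref{thm:first} to a second moment. The hybrid large sieve bounds this moment by $(qT)^{3/2+\e}$, and \cite[Section 1.4]{GHLN24} identifies this as the obstacle to further progress. We save a power for every modulus. Selfduality is not needed for this.

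\begin{theorem}
\label{thm:second}
Let $F$ be a Hecke--Maa\ss{} cusp form for $\SL_3(\Z)$. For all $q\geq1$ and $T\geq1$,
\[\sum_{\psi\bmod q}\int_{-T}^{T}\left|L\left(\frac12+it,F\otimes\psi\right)\right|^2dt\ll_{F,\e}(qT)^{\frac{18}{13}+\e}.\]
\end{theorem}

We prove Theorem \ref{thm:second} in an additive form. Let $A_F(m,n)$ be the Hecke eigenvalues of $F$, fix $V\in C_c^\infty(0,\infty)$, and put
\[\Sc(\alpha)\coloneqq\sum_{n=1}^\infty A_F(1,n)V\left(\frac nN\right)e(n\alpha).\]
The mean square of $\Sc$ over $[0,1]$ is $O(N)$. Let $\|\cdot\|$ denote the distance to the nearest integer.

\begin{theorem}
\label{thm:additive}
Let $F$ be a Hecke--Maa\ss{} cusp form for $\SL_3(\Z)$, let $q$ be a positive integer, and suppose that $q/N\leq\delta\leq1$. Then
\[\int\limits_{\substack{0\leq\alpha\leq1\\ \|q\alpha\|\leq\delta}}|\Sc(\alpha)|^2\,d\alpha\ll_{F,V,\e}N^{\e}\left(N^{\frac{12}{13}}+N^{\frac{14}{13}}\delta^{\frac12}+N^{\frac54}\delta\right).\]
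\end{theorem}

\subsubsection{A Sketch of the Proof}

Let $H\approx N^{1/13}$ and $R=H^2$. A typical $\alpha$ lies within about $1/N$ of roughly $H$ fractions $h/c$ with $c\approx(HN)^{1/2}$. The Vorono\u{\i} formula turns $\Sc(h/c)$ into a sum of Kloosterman sums modulo $c$. If $c=br$ with $r\approx R$ prime, we can fix $b$ and obtain cancellation as $r$ and $h$ vary. This is carried out in Section \ref{sect:char}.

The difficulty lies with those $\alpha$ for which few of the denominators have such a prime factor. It is not enough to know that they form a set of small measure, because $|\Sc|^2$ could concentrate on this set. We therefore bound the variance of the number of good denominators with respect to the measure $|\Sc(\alpha)|^2\,d\alpha$ itself. The sum $\Sc(\alpha)$ is a Fourier coefficient of $F$ along a two-dimensional unipotent group, and the condition $r\mid c$ is detected by summing $F$ over lattices attached to a flag in $\Fb_r^3$. This majorises the variance by the integral over $\SL_3(\Z)\backslash\SL_3(\R)$ of a sum over integral $3\times2$ matrices. Poisson summation turns the terms with two distinct primes into a sum of the same shape with $R^{12}/N$ in place of $N$, in which we need no cancellation. The outcome, in Sections \ref{sect:flags} and \ref{sect:approx}, is that the bad set carries a proportion at most about $1/H+R^6/N\approx N^{-1/13}$ of the mass.

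\subsection{Previous Results}

The first moment method for these $L$-functions is due to Li \cite{Li11} and, in the conductor aspect, to Blomer \cite{Blo12}; it descends from the cubic moment of Conrey and Iwaniec \cite{CI00}. Lin, Nunes, and Qi \cite{LNQ23} reached the exponent $3/5$ for $q=1$. The hybrid theory in \cite{GHLN24}, which builds on work of Petrow and Young \cite{PY23}, is used here without change. For forms that need not be selfdual, subconvexity in the twist aspect is due to Munshi \cite{Mun15}; the hybrid exponent $3/4-1/36$ for prime conductors is proved in \cite{Lin21}, and over number fields in \cite{Sch26}. Moments of twisted $\GL_3$ $L$-functions with an additional average over the modulus are studied in \cite{BL25,LLL26}.

For $q=1$, Dasgupta, Leung, and Young \cite{DLY24} proved Theorem \ref{thm:second} with the exponent $4/3$ and deduced the subconvexity exponent $4/7$. In that case their results are stronger than ours. The point of the present paper is the dependence on $q$.

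Several earlier ideas enter the proof. Farey dissections with a chosen set of denominators go back to Jutila \cite{Jut92}, and the use of factorable denominators with the $\GL_3$ Vorono\u{\i} formula to Munshi \cite{Mun13}. The sequence of Vorono\u{\i} summation, duality, and Poisson summation is that of \cite{ALM22,DLY24}. Lemma \ref{lem:bilinear} is a variant of the double large sieve of Bombieri and Iwaniec \cite{BI86}, and Lemma \ref{lem:hyperbola} is an argument of Heath-Brown \cite{H-B78} (see also \cite{CG11}). Section \ref{sect:flags} combines Tur\'an's variance method with the unfolding behind Siegel's mean value theorem \cite{Sie45}.

\subsection{Limitations}

The natural goal is the Weyl exponent $1/2$ in Theorem \ref{thm:sub} (1). It would follow from Theorem \ref{thm:second} with exponent $1$, and we do not reach it. At the critical length $N=(qT)^{3/2}$, the last two terms in Theorem \ref{thm:additive} are $O((qT)^{11/8+\e})$. Our exponent is determined by the first term, which is the bound for the mass of the bad set.

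\subsection*{Notation}

Implied constants may depend on $F$, $V$, and $\e$, and the value of $\e$ may change between occurrences. When the length $N$ is in play, we fix a small $\eta>0$, put $Z\coloneqq N^\eta$, assume that $N$ is large in terms of $\eta$, and write $A\preccurlyeq B$ if $A\ll_\eta Z^{O(1)}B$ with an absolute exponent. Inverses of residue classes are denoted by a bar, and $S(m,n;c)$ is the Kloosterman sum.

\section{Summation Formul\ae{}}

\subsection{The Fourier Expansion}

We refer to \cite[Chapters 6 and 7]{Gol06} for the standard facts below. We regard $F$ as a function on $\GL_3(\R)$ that is invariant under $\GL_3(\Z)$ on the left and under $\R^\times\mathrm{O}(3)$ on the right. It is bounded, as are its derivatives under the right action of the Lie algebra. The Rankin--Selberg method and the Hecke relations give
\begin{equation}
\label{eqn:RS}
\sum_{n\leq x}|A_F(1,n)|^2\ll x,\qquad\sum_{m,n=1}^\infty\frac{|A_F(m,n)|^2}{(mn)^{1+\e}}<\infty.
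\end{equation}

Let $G\coloneqq\SL_3(\R)$ and $\Gamma\coloneqq\SL_3(\Z)$. For a column vector $x\in\R^2$ and for $\alpha\in\R$, $y_1,y_2>0$, put
\[u(x)\coloneqq\begin{pmatrix}1_2&x\\0&1\end{pmatrix},\qquad\bE\coloneqq\begin{pmatrix}1&0\\0&1\\0&0\end{pmatrix},\qquad g(\alpha,y_1,y_2)\coloneqq(y_1^2y_2)^{-\frac13}\begin{pmatrix}y_1y_2&\alpha y_1&0\\0&y_1&0\\0&0&1\end{pmatrix},\]
and let $\UU\coloneqq u(\R^2)$. For a row vector $\bn\in\Z^2$, define
\[F_{\bn}(g)\coloneqq\int_{[0,1]^2}F(u(x)g)e(-\bn x)\,dx.\]
Then $F_{\mathbf 0}=0$ by cuspidality, and $\sum_{\bn}|F_{\bn}(g)|^2\ll1$ by Parseval's identity. For $\gamma\in\SL_2(\Z)$,
\begin{equation}
\label{eqn:equivariance}
F_{\bn\gamma}(g)=F_{\bn}(\diag(\gamma,1)g).
\end{equation}
For $m\neq0$, we have the Whittaker expansion
\begin{equation}
\label{eqn:Whittaker}
F_{(0,m)}(g(\alpha,y_1,y_2))=\sum_{n\neq0}\frac{A_F(|m|,|n|)}{|mn|}W(|m|y_1,|n|y_2)e(n\alpha).
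\end{equation}
The function $W$ is smooth and not identically zero. The Langlands parameters of $F$ have real parts less than $1/2$ in absolute value, so the Mellin--Barnes integral for $W$ gives $W(y_1,y_2)\ll y_1^{1-a_1}y_2^{1-a_2}$ for all fixed $a_1,a_2\geq1/2$.

For a real $3\times2$ matrix $\bM$, let $\area(\bM)$ be the area of the parallelogram spanned by its columns.

\begin{lemma}
\label{lem:coefficients}
Let $g\in G$, let $w\in\Z^2$ be a primitive column vector, and put $\xi\coloneqq|g^{-1}\bE w|$ and $\Delta\coloneqq\area(g^{-1}\bE)$. Then
\[\sum_{\bn}|\bn w|^{\e}|F_{\bn}(g)|^2\ll(\xi\Delta)^{\e},\qquad\sum_{\bn w=0}|F_{\bn}(g)|^2\ll\frac{\xi}{\Delta^2}(\xi\Delta)^{\e}.\]
\end{lemma}

\begin{proof}
By \eqref{eqn:equivariance} and the Iwasawa decomposition, we may assume that $w={}^t(1,0)$ and $g=g(\alpha,y_1,y_2)$. Then $\xi\Delta=(y_1y_2)^{-1}$ and $\xi\Delta^{-2}=y_1$. Since $u(tw)g=gu(t\xi\Delta w)$ and $F$ has bounded derivatives, Parseval's identity gives $\sum_{\bn}|\bn w|^2|F_{\bn}(g)|^2\ll(\xi\Delta)^2$. The first bound follows by H\"older's inequality. For the second, we insert $W(y_1,y_2)\ll y_1^{1/2-\e}y_2^{-\e}$ into \eqref{eqn:Whittaker}. By the Cauchy--Schwarz inequality,
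\[\sum_{m\neq0}|F_{(0,m)}(g)|^2\ll y_1(y_1y_2)^{-2\e}\sum_{m,n=1}^\infty\frac{|A_F(m,n)|^2}{m^{1+2\e}n^{1+\e}},\]
and the series converges by \eqref{eqn:RS}.
\end{proof}

\subsection{Unfolding}

The map $\UU g\mapsto g^{-1}\bE$ identifies $\UU\backslash G$ with the real $3\times2$ matrices of rank two. We give $\UU\backslash G$ the Lebesgue measure under this identification and normalise Haar measure on $G$ accordingly. In the coordinates $g(\alpha,y_1,y_2)k$ with $k\in\mathrm{SO}(3)$, the measure on $\UU\backslash G$ is a constant multiple of $(y_1y_2)^{-3}\,d\alpha\,dy_1\,dy_2\,dk$.

The $\Gamma$-orbits of integral $3\times2$ matrices of rank two are represented by $\bE\bB$, where $\bB$ runs over nonsingular integral $2\times2$ matrices modulo $\GL_2(\Z)$ on the left. There are $\varsigma(d)\coloneqq\sum_{a\mid d}a$ orbits with $|\det\bB|=d$, and each stabiliser is $u(\Z^2)$. Hence if $\phi(\gamma\bM,\gamma g)=\phi(\bM,g)$ for all $\gamma\in\Gamma$, then
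\begin{equation}
\label{eqn:unfold}
\int_{\Gamma\backslash G}\sum_{\operatorname{rank}\bM=2}\Phi(g^{-1}\bM)\phi(\bM,g)\,dg=\sum_{\bB}\int_{\UU\backslash G}\Phi(g^{-1}\bE\bB)\int_{[0,1]^2}\phi(\bE\bB,u(x)g)\,dx\,dg.
\end{equation}
Taking $g^{-1}\bE\bB$ as the variable of integration introduces the factor $|\det\bB|^{-3}$. In particular, both sides converge absolutely if $\Phi$ is integrable and $\phi$ is bounded.

\subsection{The \texorpdfstring{$\GL_3$}{GL3} Vorono\u{\i} Summation Formula}

\begin{lemma}
\label{lem:Voronoi}
Let $c\leq C\leq N$ and $(h,c)=1$, and put $N'\coloneqq Z^4C^3/N$. Then
\[\sup_{|\beta|\leq Z/N}\left|\Sc\left(\frac hc+\beta\right)\right|^2\preccurlyeq N^{-10}+\frac Nc\sum_{\pm}\sum_{d\mid c}\int_{-Z^2}^{Z^2}\Bigg|\sum_{n\leq N'/d^2}\frac{A_F(n,d)}{n^{1/2-i\tau}}S\left(\pm\overline h,n;\frac cd\right)\Bigg|^2d\tau.\]
\end{lemma}

\begin{proof}
Let $\widetilde V_\beta(s)\coloneqq\int_0^\infty V(x)e(N\beta x)x^{s-1}\,dx$, which is $O_A((1+|s|/Z)^{-A})$ in vertical strips. The Vorono\u{\i} formula \cite[Theorem 1.18]{MS06} states that
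\[\Sc\left(\frac hc+\beta\right)=c\sum_\pm\sum_{d\mid c}\sum_{n=1}^\infty\frac{A_F(n,d)}{nd}S\left(\pm\overline h,n;\frac cd\right)\frac1{2\pi i}\int_{(-1)}\widetilde V_\beta(s)\mathscr G^\pm(1-s)\left(\frac{Nnd^2}{c^3}\right)^sds,\]
where the gamma factor $\mathscr G^\pm(1-s)$ is holomorphic for $\Re(s)\leq1/2$ and is $O((1+|s|)^{3/2-3\Re(s)})$ in vertical strips there. Moving the contour far to the left shows that the terms with $nd^2>N'$ are negligible. In the other terms we move to $s=1/2+i\tau$, truncate to $|\tau|\leq Z^2$, and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Sums over Flags}
\label{sect:flags}

In this section, $H$ is large, $R\coloneqq H^2$, and $\RR$ is a set of at least $R/(2\log R)$ primes $r\in[R,2R]$, each satisfying $|A_F(1,r)|\leq\log R$.

\subsection{A Function on Flags}

For a lattice $\Lambda=\gamma^{-1}\Z^3$ with $\gamma\in\GL_3(\Q)$, put $F(\Lambda;g)\coloneqq F(\gamma g)$. This is well defined, and $F(\gamma\Lambda;\gamma g)=F(\Lambda;g)$ for all $\gamma\in\GL_3(\Q)$. We often omit $g$. Since $F$ is a Hecke eigenform,
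\begin{equation}
\label{eqn:Hecke}
\sum_{[\Lambda':\Lambda]=r}F(\Lambda')=\lambda_r^+F(\Lambda),\qquad\sum_{[\Lambda:\Lambda']=r}F(\Lambda')=\lambda_r^-F(\Lambda),
\end{equation}
where $\lambda_r^\pm$ are complex conjugates of absolute value $r|A_F(1,r)|$. For $r\in\RR$, set
\[\theta_r\coloneqq\frac{\lambda_r^+\lambda_r^-}{r^2+r+1}\ll H^\e,\qquad\kappa_r\coloneqq\frac{r-\theta_r}{r+1}=1+o(1).\]

A flag $(\lf,\pl)$ consists of a line $\lf$ contained in a plane $\pl$ of $\Fb_r^3$. It determines lattices
\[\Lambda_{\pl}\coloneqq\{x\in\Z^3:x\bmod r\in\pl\}\subset\Z^3\subset\Lambda^{\lf}\coloneqq\tfrac1r\{x\in\Z^3:x\bmod r\in\lf\}.\]
As $\Lambda^{\lf}/\Lambda_{\pl}\cong\Fb_r^2$, there are $r+1$ lattices strictly between $\Lambda_{\pl}$ and $\Lambda^{\lf}$. Define
\[\GG_r(\lf,\pl;g)\coloneqq\frac1r\Bigg(\sum_{\Lambda_{\pl}\subsetneq\Lambda\subsetneq\Lambda^{\lf}}F(\Lambda)-\frac{\lambda_r^+}{r+1}F(\Lambda_{\pl})-\frac{\lambda_r^-}{r+1}F(\Lambda^{\lf})-\kappa_rF(\Z^3)\Bigg)\ll1.\]
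The last three terms are included to make the following sums small.

\begin{lemma}
\label{lem:marginals}
For $r\in\RR$ and every line $\lf_0$,
\[\sum_{\pl\supset\lf_0}\GG_r(\lf_0,\pl)\ll H^\e,\qquad\sum_{\pl\supset\lf_0}\sum_{\lf\subset\pl}\GG_r(\lf,\pl)\ll H^\e,\qquad\sum_{\pl}\sum_{\lf\subset\pl}\GG_r(\lf,\pl)=0.\]
\end{lemma}

\begin{proof}
Fix $\pl$. A lattice $\Lambda\neq\Z^3$ containing $\Lambda_{\pl}$ with index $r$ lies in $\Lambda^{\lf}$ for exactly one $\lf\subset\pl$, determined by $\Lambda^{\lf}=\Lambda+\Z^3$, while $\Z^3$ lies in all $r+1$ of them. So the first term in the brackets sums over $\lf\subset\pl$ to $\lambda_r^+F(\Lambda_{\pl})+rF(\Z^3)$. This gives the first of the identities
\begin{align*}
r\sum_{\lf\subset\pl}\GG_r(\lf,\pl)&=\theta_rF(\Z^3)-\frac{\lambda_r^-}{r+1}\sum_{\lf\subset\pl}F(\Lambda^{\lf}),\\
r\sum_{\pl\supset\lf}\GG_r(\lf,\pl)&=\theta_rF(\Z^3)-\frac{\lambda_r^+}{r+1}\sum_{\pl\supset\lf}F(\Lambda_{\pl}),
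\end{align*}
and the second is proved in the same way. The second identity implies the first claim. The other claims follow from the first identity, since by \eqref{eqn:Hecke},
\[\sum_{\pl\supset\lf_0}\sum_{\lf\subset\pl}F(\Lambda^{\lf})=\lambda_r^+F(\Z^3)+rF(\Lambda^{\lf_0}),\qquad\sum_{\pl}\sum_{\lf\subset\pl}F(\Lambda^{\lf})=(r+1)\lambda_r^+F(\Z^3).\qedhere\]
\end{proof}

Next we show that $\GG_r$ detects divisibility by $r$. Let $\pl_0\coloneqq\bE\Fb_r^2$.

\begin{lemma}
\label{lem:detect}
Let $r\in\RR$, let $w\in\Z^2$ be primitive, and let $\lf$ be spanned by $\bE w$. Then
\[\GG_r(\lf,\pl_0;g)=\sum_{r\mid\bn w}F_{\bn}(g)-\frac{\kappa_r}rF(g)+\EE_{r,w}(g),\]
where $\EE_{r,w}\ll H^\e/R$, and $x\mapsto\EE_{r,w}(u(x)g)$ is $\Z^2$-periodic with Fourier coefficients supported on the $\bn$ with $r\mid\bn w$. Moreover,
\begin{equation}
\label{eqn:imprimitive}
\sum_{\bn\in r\Z^2}|F_{\bn}(g)|^2\ll\frac{H^\e}{R^2}.
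\end{equation}
\end{lemma}

\begin{proof}
The lattices strictly between $\Lambda_{\pl_0}$ and $\Lambda^{\lf}$ are $u(-jw/r)\Z^3$ for $0\leq j<r$, together with $\Lambda'\coloneqq\Lambda_{\pl_0}+\Z\bE w/r$. The first $r$ of these contribute $r^{-1}\sum_jF(u(jw/r)g)=\sum_{r\mid\bn w}F_{\bn}(g)$. Thus $\EE_{r,w}$ is a combination of $F(\Lambda')$, $F(\Lambda_{\pl_0})$, and $F(\Lambda^{\lf})$ with coefficients $O(H^\e/R)$. These three lattices are stable under $u(\Z^2)$ and $u(w/r)$, which gives the claim about Fourier coefficients.

The $r^2$ lattices $u(-x/r)\Z^3$ with $x\in\Z^2/r\Z^2$ are all but $r+1$ of the lattices containing $\Lambda_{\pl_0}$ with index $r$. By \eqref{eqn:Hecke}, $r^{-2}\sum_xF(u(x/r)g)\ll H^\e/R$ uniformly in $g$. Parseval's identity now gives \eqref{eqn:imprimitive}.
\end{proof}

\subsection{Mean Values over Matrices}

Let $X_1,X_2>0$, put $X\coloneqq(X_1X_2)^{1/2}$, and for a real matrix $\bM$ with columns $m_1,m_2\in\R^3$, define
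\begin{equation}
\label{eqn:Phi}
\Phi(\bM)\coloneqq\exp\left(-\frac{\pi|m_1|^2}{X_1^2}-\frac{\pi|m_2|^2}{X_2^2}\right),
\end{equation}
which has integral $X^6$. Let $\Sigma\subset\Z^2$ be a set of at most $H$ primitive column vectors $\sigma={}^t(\sigma_1,\sigma_2)$, no two of which are proportional. We call $(X_1,X_2,\Sigma)$ \emph{admissible} if
\[H^{11/6}\leq X\leq H^3\quad\text{and}\quad\max\{1,|\sigma_i|\}X_i\leq XH^{1/2}\quad\text{for $\sigma\in\Sigma$ and $i\in\{1,2\}$.}\]
Distinct $\sigma,\sigma'\in\Sigma$ then satisfy $0<|\det(\sigma,\sigma')|\leq2H<R$.

Let $\VV_r(\lf,\pl,\sigma)$ be the three-dimensional space of $3\times2$ matrices $\bM$ over $\Fb_r$ with $\bM\sigma\in\lf$ and $\bM\Fb_r^2\subset\pl$. For an integral matrix $\bM$, put
\[\FF_r(\bM,g)\coloneqq\sum_{\sigma\in\Sigma}\ \sum_{\substack{(\lf,\pl)\\ \bM\bmod r\,\in\,\VV_r(\lf,\pl,\sigma)}}\GG_r(\lf,\pl;g).\]
Then $\FF_r(\gamma\bM,\gamma g)=\FF_r(\bM,g)$ for $\gamma\in\Gamma$. The inner sum has one term if $\bM$ has rank two modulo $r$, and otherwise it is one of the three sums in Lemma \ref{lem:marginals}. Hence
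\begin{equation}
\label{eqn:FFtrivial}
\FF_r(\bM,g)\ll H^{1+\e},\qquad\FF_r(\mathbf 0,g)=0.
\end{equation}

\begin{lemma}
\label{lem:mean}
Let $(X_1,X_2,\Sigma)$ be admissible, and let $\Phi_{r,r'}$ be measurable functions with $|\Phi_{r,r'}|\leq\Phi$. With $\bM$ running over all integral $3\times2$ matrices,
\begin{align}
\label{eqn:diagonal}
\sum_{r\in\RR}\int_{\Gamma\backslash G}\sum_{\bM}\Phi(g^{-1}\bM)|\FF_r(\bM,g)|^2\,dg&\ll H^{1+\e}X^6,\\
\label{eqn:full}
\sum_{r,r'\in\RR}\Bigg|\int_{\Gamma\backslash G}\sum_{\bM}\Phi_{r,r'}(g^{-1}\bM)\FF_r(\bM,g)\overline{\FF_{r'}(\bM,g)}\,dg\Bigg|&\ll H^{2+\e}X^6.
\end{align}
\end{lemma}

\begin{proof}
A matrix of rank one has columns $av,bv$ with $v\in\Z^3$ and $(a,b)\in\Z^2$ nonzero. By Siegel's mean value theorem \cite{Sie45},
\[\int_{\Gamma\backslash G}\sum_{\operatorname{rank}\bM=1}\Phi(g^{-1}\bM)\,dg\ll\sum_{(a,b)\neq(0,0)}\left(\frac{a^2}{X_1^2}+\frac{b^2}{X_2^2}\right)^{-\frac32}\ll H^{\frac32}X^3\leq\frac{X^6}{R^2}.\]
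In view of \eqref{eqn:FFtrivial}, matrices of rank at most one contribute acceptably to both sums.

For matrices of rank two we use \eqref{eqn:unfold}. Fix $g$ and $\bM=\bE\bB$, and put
\[d\coloneqq|\det\bB|,\qquad\xi\coloneqq\max_{\sigma\in\Sigma}|g^{-1}\bM\sigma|,\qquad\Delta\coloneqq\area(g^{-1}\bM).\]
Let $w_\sigma$ be a primitive vector proportional to $\bB\sigma$, so that $|g^{-1}\bE w_\sigma|\leq\xi$ and $\area(g^{-1}\bE)=\Delta/d$. Let $\phi_r(\bn)$ be the Fourier coefficients of $x\mapsto\FF_r(\bM,u(x)g)$. After the integration over $x$, the integrands for \eqref{eqn:diagonal} and \eqref{eqn:full} are at most $\Phi(g^{-1}\bM)$ times
\[I_1\coloneqq\sum_{\bn}\sum_r|\phi_r(\bn)|^2\quad\text{and}\quad I_2\coloneqq\sum_{\bn}\Big(\sum_r|\phi_r(\bn)|\Big)^2\]
respectively.

Put $\nu_r(\bn)\coloneqq\#\{\sigma:r\mid\bn w_\sigma\}$ if $r\nmid d$, put $\nu_r(\bn)\coloneqq0$ if $r\mid d$, and let $\nu\coloneqq\sum_r\nu_r$. By Lemma \ref{lem:detect} and \eqref{eqn:FFtrivial}, the sequence $\phi_r(\bn)-\nu_r(\bn)F_{\bn}(g)$ has $\ell^2$-norm $O(H^{1+\e}/R)$ if $r\nmid d$ and $O(H^{1+\e})$ if $r\mid d$. When $r\nmid d$, the $w_\sigma$ are pairwise independent modulo $r$, so $\nu_r(\bn)\leq1$ unless $\bn\in r\Z^2$. Using \eqref{eqn:imprimitive} for the latter $\bn$, together with Minkowski's inequality, we obtain
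\begin{align*}
I_1&\ll\sum_{\bn}\nu(\bn)|F_{\bn}(g)|^2+H^\e+\mathbf 1_{d\geq R}\,H^{2+\e}d^\e,\\
I_2&\ll\sum_{\bn}\nu(\bn)^2|F_{\bn}(g)|^2+H^{2+\e}d^\e.
\end{align*}
If $\bn\neq\mathbf0$, then at most one $\sigma$ has $\bn w_\sigma=0$, and it contributes $O(R)$ to $\nu(\bn)$. Every other $\sigma$ contributes $O(|\bn w_\sigma|^\e)$. Lemma \ref{lem:coefficients} and the bound $\sum_{\bn}|F_{\bn}(g)|^2\ll1$ therefore give, for $j\in\{1,2\}$,
\[\sum_{\bn}\nu(\bn)^j|F_{\bn}(g)|^2\ll(1+\xi\Delta)^\e\left(H^j+R^j\min\left\{1,\frac{H\xi d^2}{\Delta^2}\right\}\right).\]

We now take $g^{-1}\bM=(X_1z_1,X_2z_2)$ as the variable of integration. Then $\xi\leq XH^{1/2}(|z_1|+|z_2|)$ and $\Delta=X^2\area(z_1,z_2)$, and each $d$ has weight $\varsigma(d)d^{-3}$. For $A>0$,
\[\sum_{d=1}^\infty\frac{\varsigma(d)}{d^3}\min\{1,Ad^2\}\ll A^{\frac12},\qquad\sum_{d\geq R}\frac{\varsigma(d)}{d^{3-\e}}\ll R^{\e-1}.\]
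The function $\area(z_1,z_2)^{-1}$, multiplied by any polynomial, is integrable against a Gaussian on $\R^3\times\R^3$. Hence $I_j$ contributes
\[\ll H^\e X^6\left(H^j+R^jH^{\frac34}X^{-\frac32}\right)\leq H^\e X^6\left(H^j+H^{2j-2}\right)\ll H^{j+\e}X^6.\qedhere\]
\end{proof}

\subsection{The Variance}

We call $\bn\in\Z^2$ \emph{poor} for $\Sigma$ if
\[\nu(\bn)\coloneqq\#\{(r,\sigma)\in\RR\times\Sigma:r\mid\bn\sigma\}\leq\frac H{(\log H)^2}.\]

\begin{proposition}
\label{prop:poor}
Let $(X_1,X_2,\Sigma)$ be admissible with $X=H^{13/6}$ and $|\Sigma|\gg H$. Then
\[\int_{\UU\backslash G}\Phi(g^{-1}\bE)\sum_{\bn\textup{ poor}}|F_{\bn}(g)|^2\,dg\ll H^{12+\e}.\]
\end{proposition}

\begin{proof}
We first prove that
\begin{equation}
\label{eqn:variance}
\int_{\Gamma\backslash G}\sum_{\bM}\Phi(g^{-1}\bM)\Big|\sum_{r\in\RR}\FF_r(\bM,g)\Big|^2dg\ll H^{14+\e}.
\end{equation}
On opening the square, the terms $r=r'$ are bounded by \eqref{eqn:diagonal}.

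For the terms $r\neq r'$, write $g^\iota\coloneqq{}^tg^{-1}$ and let $\widetilde F(g)\coloneqq F(g^\iota)$ be the dual form. Let $\widetilde\GG_r$ and $\widetilde\FF_r$ be formed from $\widetilde F$ and from the set $\Sigma^\perp$ of vectors $\sigma^\perp\coloneqq{}^t(-\sigma_2,\sigma_1)$. We have $F(\Lambda;g)=\widetilde F(\Lambda^\vee;g^\iota)$, where $\Lambda^\vee$ is the dual lattice. Duality takes $\Lambda_{\pl}$ to $\Lambda^{\pl^\perp}$ and $\Lambda^{\lf}$ to $\Lambda_{\lf^\perp}$, and it interchanges $\lambda_r^+$ and $\lambda_r^-$. Therefore
\[\GG_r(\lf,\pl;g)=\widetilde\GG_r(\pl^\perp,\lf^\perp;g^\iota).\]
The orthogonal complement of $\VV_r(\lf,\pl,\sigma)$ under the pairing $\operatorname{tr}({}^t\bM'\bM)$ is $\VV_r(\pl^\perp,\lf^\perp,\sigma^\perp)$. Indeed, by the action of $\SL_2(\Fb_r)$ it suffices to check this for $\sigma={}^t(1,0)$, when the two spaces are $\lf\times\pl$ and $\lf^\perp\times\pl^\perp$.

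Now $\FF_r\overline{\FF_{r'}}$ is a linear combination of indicator functions of lattices of index $(rr')^3$, each defined by one such subspace modulo $r$ and one modulo $r'$. Poisson summation on each lattice gives
\[\sum_{\bM}\Phi(g^{-1}\bM)\FF_r(\bM,g)\overline{\FF_{r'}(\bM,g)}=\frac1{(rr')^3}\sum_{\bM}\widehat\Phi\left(\frac{(g^\iota)^{-1}\bM}{rr'}\right)\widetilde\FF_r(\bM,g^\iota)\overline{\widetilde\FF_{r'}(\bM,g^\iota)}.\]
Here $0\leq\widehat\Phi(\bM/rr')\leq X^6\Phi^*(\bM)$, where $\Phi^*$ is the Gaussian \eqref{eqn:Phi} with parameters $X_i^*\coloneqq4R^2/X_i$. Their geometric mean is $X^*=4H^{11/6}$, and $X_1^*/X^*=X_2/X$, $X_2^*/X^*=X_1/X$. So $(X_1^*,X_2^*,\Sigma^\perp)$ is admissible. The map $g\mapsto g^\iota$ preserves $\Gamma$ and Haar measure. By \eqref{eqn:full} for $\widetilde F$, the terms $r\neq r'$ contribute $O(R^{-6}X^6H^{2+\e}(X^*)^6)=O(H^{14+\e})$. This proves \eqref{eqn:variance}.

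By positivity, we may keep only the orbit of $\bE$ in \eqref{eqn:variance} and then unfold. Let $\phi(\bn)$ be the $\bn$-th Fourier coefficient of $x\mapsto\sum_r\FF_r(\bE,u(x)g)$, so that
\[\int_{\UU\backslash G}\Phi(g^{-1}\bE)\sum_{\bn}|\phi(\bn)|^2\,dg\ll H^{14+\e}.\]
By Lemma \ref{lem:detect}, $\phi(\bn)$ is the sum of $(\nu(\bn)-\nu_0)F_{\bn}(g)$ and of the $\bn$-th Fourier coefficients of $\nu(\bn)$ of the functions $\EE_{r,\sigma}$, where
\[\nu_0\coloneqq|\Sigma|\sum_{r\in\RR}\frac{\kappa_r}r\gg\frac H{\log H}.\]
For poor $\bn$ we have $\nu(\bn)\leq\nu_0/2\leq H$. The Cauchy--Schwarz inequality and Parseval's identity give
\[\nu_0^2\sum_{\bn\text{ poor}}|F_{\bn}(g)|^2\ll\sum_{\bn}|\phi(\bn)|^2+H\sum_{r,\sigma}\sup|\EE_{r,\sigma}|^2\ll\sum_{\bn}|\phi(\bn)|^2+H^\e.\]
Integrating against $\Phi(g^{-1}\bE)$ completes the proof.
\end{proof}

\section{Rational Approximations with Factorable Denominators}
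\label{sect:approx}

Let $q\leq N$ be a positive integer, and set
\begin{equation}
\label{eqn:parameters}
X\coloneqq ZN^{\frac16},\qquad H\coloneqq X^{\frac6{13}},\qquad R\coloneqq H^2,\qquad C\coloneqq4(HN)^{\frac12}.
\end{equation}
Let $\RR$ consist of the primes $r\in[R,2R]$ with $r\nmid q$ and $|A_F(1,r)|\leq\log R$. By \eqref{eqn:RS} and the prime number theorem, $|\RR|\geq R/(2\log R)$. Let $\CC$ be the set of integers $c\in[C/Z,C]$ that have a prime factor in $\RR$ and satisfy $(c,q)\leq Z$.

\begin{proposition}
\label{prop:cover}
There is a measurable set $\mathfrak E\subset[0,1]$ with
\[\int_{\mathfrak E}|\Sc(\alpha)|^2\,d\alpha\preccurlyeq N^{\frac{12}{13}}\]
such that every $\alpha\in[0,1]\setminus\mathfrak E$ satisfies $|\alpha-h/c|\leq Z/N$ for at least $H/Z$ reduced fractions $h/c$ with $c\in\CC$.
\end{proposition}

For $w={}^t(h,c)$, define $|w|_\alpha^2\coloneqq N(h-c\alpha)^2+c^2/N$. The lattice $\Z^2$ has covolume $1$ for this norm. Given $1\leq y\leq2N$ and a set $\PP$ of primitive row vectors, let $n_{y,\PP}(\alpha)$ count the matrices in $\SL_2(\Z)$ whose bottom row lies in $\PP$ and whose columns satisfy $|w_1|_\alpha\leq4y^{-1/2}$ and $|w_2|_\alpha\leq4y^{1/2}$.

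\begin{lemma}
\label{lem:transfer}
Let $\Phi$ be as in \eqref{eqn:Phi} with $X_1=Xy^{-1/2}$ and $X_2=Xy^{1/2}$. Then
\[\int_0^1|\Sc(\alpha)|^2n_{y,\PP}(\alpha)\,d\alpha\preccurlyeq1+\int_{\UU\backslash G}\Phi(g^{-1}\bE)\sum_{\bn\in\PP}|F_{\bn}(g)|^2\,dg.\]
\end{lemma}

\begin{proof}
By \eqref{eqn:equivariance} and a change of variables, the integral on the right is a constant multiple of
\begin{equation}
\label{eqn:folded}
\int_0^\infty\int_0^\infty\int_0^1|F_{(0,1)}(g)|^2\sum_{\substack{\gamma\in\SL_2(\Z)\\(0,1)\gamma\in\PP}}\Phi(g^{-1}\bE\gamma)\,\frac{d\alpha\,dy_1\,dy_2}{(y_1y_2)^3},\qquad g=g(\alpha,y_1,y_2).
\end{equation}
The integrand has period $1$ in $\alpha$.

After splitting $V$ into finitely many pieces of short support, we may fix a compact rectangle $\Omega_0\subset(0,\infty)^2$ of positive area such that $W(y_1,xv)\neq0$ for all $(y_1,v)\in\Omega_0$ and all $x$ in the support of $V$. For $(y_1,v)\in\Omega_0$, let $\omega$ be the Schwartz function with $\int\omega(\beta)e(\beta x)\,d\beta=xV(x)/W(y_1,xv)$, the right-hand side being zero outside the support of $V$. Its Schwartz seminorms are bounded uniformly on $\Omega_0$. By \eqref{eqn:Whittaker},
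\[\Sc(\alpha)=N\int_{-\infty}^\infty F_{(0,1)}(g')\omega(\beta)\,d\beta,\qquad g'\coloneqq g\left(\alpha+\frac\beta N,y_1,\frac vN\right).\]
Thus for any fixed $A$,
\[|\Sc(\alpha)|^2\ll N^{-A}+N^2\int_{\Omega_0}\int_{-Z}^Z|F_{(0,1)}(g')|^2\,d\beta\,dy_1\,dv.\]
In this range, $|g'^{-1}\bE w|\asymp N^{1/6}|w|_{\alpha+\beta/N}\ll X|w|_\alpha$. So $\Phi(g'^{-1}\bE\gamma)\gg1$ for every $\gamma$ counted by $n_{y,\PP}(\alpha)$. We multiply by $n_{y,\PP}(\alpha)\leq N^{O(1)}$ and integrate over $\alpha$. With $y_2=v/N$, we have $N^2\,dy_1\,dv\asymp(y_1y_2)^{-3}\,dy_1\,dy_2$, so for each $\beta$ the resulting integral is bounded by a constant multiple of \eqref{eqn:folded}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Let $\gamma=(w_1,w_2)\in\SL_2(\Z)$ be a reduced basis for $|\cdot|_\alpha$, and let $y(\alpha)\geq1$ be the least power of $2$ with $y(\alpha)\geq|w_1|_\alpha^{-2}$. Then $y=y(\alpha)$ satisfies $y\leq2N$, $|w_1|_\alpha\leq2y^{-1/2}$, and $|w_2|_\alpha\leq2y^{1/2}$.

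We first put into $\mathfrak E$ all $\alpha$ with $y(\alpha)>H$. Let $\PP$ be the set of all primitive vectors. If $y(\alpha)=y$, the bases $(w_1,w_2+jw_1)$ with $0\leq j<y$ show that $n_{y,\PP}(\alpha)\geq y$. By Lemma \ref{lem:transfer}, the integral of $|\Sc|^2$ over these $\alpha$ is $\preccurlyeq X^6/y$. The total over $y>H$ is $\preccurlyeq N^{12/13}$.

For each power of two $y\leq H$, let $\Sigma_y$ be the set of primitive $\sigma$ with $1\leq\sigma_1\leq(Hy)^{1/2}$ and $1\leq\sigma_2\leq(H/y)^{1/2}$. Then $H\ll|\Sigma_y|\leq H$, and $(Xy^{-1/2},Xy^{1/2},\Sigma_y)$ is admissible. Let $\PP_y$ be the set of primitive vectors that are poor for $\Sigma_y$. We also put into $\mathfrak E$ all $\alpha$ with $n_{y,\PP_y}(\alpha)\geq1$ for some such $y$. By Lemma \ref{lem:transfer} and Proposition \ref{prop:poor}, they contribute $\preccurlyeq H^{12}\preccurlyeq N^{12/13}$.

Now let $\alpha\notin\mathfrak E$ and $y=y(\alpha)$. The vectors ${}^t(h,c)=\gamma\sigma$ with $\sigma\in\Sigma_y$ are primitive, pairwise nonproportional, and of norm at most $4H^{1/2}<N^{1/2}$. Hence $0<|c|\leq C$ and $|h-c\alpha|\leq C/N$. Each $c$ has $O(1)$ prime factors in $\RR$, and the bottom row of $\gamma$ is not poor. So for $\gg H/(\log H)^2$ of these vectors, $c$ has a prime factor in $\RR$.

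A symmetric convex set of area $A$ contains $O(1+A/d)$ primitive vectors of a planar lattice of covolume $d$. Thus $O(H/Z)$ of our vectors have $|c|<C/Z$, and for each divisor $d>Z$ of $q$, $O(H/Z)$ of them have $d\mid c$. Since $q\leq N$, these account for $o(H/(\log H)^2)$ vectors in all. Each remaining vector gives a fraction with $|c|\in\CC$ and $|\alpha-h/c|\leq Z/N$.
\end{proof}

\section{Character Sums}
\label{sect:char}

In this section, $R\geq5$, $K\geq1$, and $1\leq M\leq R$ are arbitrary. We write
\[\mathcal N\coloneqq RK^{\frac12}+KR^{\frac12}M^{-\frac14},\qquad\mathcal H(c)\coloneqq\left\{h\in(\Z/c\Z)^\times:\left\|\frac{qh}c\right\|\leq\frac Kc\right\},\]
and $b^\square$ denotes the squarefull part of $b$. Our aim is the following large sieve inequality.

\begin{proposition}
\label{prop:sieve}
Let $b,q$ be positive integers and let $\RR$ be a set of primes in $[R,2R]$ not dividing $bq$. For any complex numbers $a_n$,
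\[\sum_{r\in\RR}\sum_{h\in\mathcal H(br)}\Bigg|\sum_{n\leq bR^2/M}a_nS(\overline h,n;br)\Bigg|^2\ll(bRK)^\e(b,q)\left(\frac{b^2R^3}M+(b^3b^\square)^{\frac12}R^2\mathcal N\right)\sum_n|a_n|^2.\]
\end{proposition}

We fix a nonnegative Schwartz function $\Omega$ with $\Omega\geq1$ on $[-1,1]$ and with Fourier transform supported in $(-1/4,1/4)$.

\subsection{A Correlation of Kloosterman Sums}

For distinct primes $r_1,r_2$ not dividing $b$, put
\[\mathfrak C(\lambda_1,\lambda_2,m;b)\coloneqq\frac1{br_1r_2}\sum_{n\bmod br_1r_2}S(\lambda_1,n;br_1)S(\lambda_2,n;br_2)e\left(\frac{mn}{br_1r_2}\right).\]

\begin{lemma}
\label{lem:correlation}
We have $\mathfrak C(\lambda_1,\lambda_2,0;b)=0$. If $b$ is squarefree and $(m,br_1r_2)=1$, then
\[\mathfrak C(\lambda_1,\lambda_2,m;b)=\sum_{jb'=b}\mu(j)S(\lambda_1\overline{jm},\lambda_2\overline{jm};b')\,e\left(-\frac{\lambda_1r_2\overline{jm}}{b'r_1}-\frac{\lambda_2r_1\overline{jm}}{b'r_2}\right).\]
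\end{lemma}

\begin{proof}
Opening the Kloosterman sums shows that $\mathfrak C$ is the sum of $e(\lambda_1\overline{x_1}/br_1+\lambda_2\overline{x_2}/br_2)$ over units $x_i$ modulo $br_i$ with $x_1r_2+x_2r_1\equiv-m\pmod{br_1r_2}$. There are no solutions if $m=0$.

In the other case, we factorise by the Chinese remainder theorem. The factor at $r_1$ is $e(-\lambda_1r_2\overline{bm}/r_1)$, and symmetrically at $r_2$. At a prime $p\mid b$, the solutions are parametrised by $z=-x_2\overline{x_1}\in\Fb_p^\times\setminus\{r_2\overline{r_1}\}$, with $\overline{x_1}=(zr_1-r_2)\overline m$ and $\overline{x_2}=(\overline zr_2-r_1)\overline m$. With $t$ the inverse of $mb/p$ modulo $p$, the factor at $p$ is
\[\sum_{z\neq0,\,r_2\overline{r_1}}e\left(\frac{t\lambda_1(z-r_2\overline{r_1})+t\lambda_2(\overline z-r_1\overline{r_2})}p\right)=S(t\lambda_1,t\lambda_2;p)\,e\left(-\frac{t\lambda_1r_2\overline{r_1}+t\lambda_2r_1\overline{r_2}}p\right)-1.\]
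Multiplying out gives the formula.
\end{proof}

The Kloosterman sum in Lemma \ref{lem:correlation} does not depend on $r_1$ or $r_2$. Apart from Weil's bound, this is all that we use about it.

\subsection{A Bilinear Estimate}

\begin{lemma}
\label{lem:hyperbola}
Let $P\geq1$, $a$, and $n$ be integers, let $D\geq1$, and suppose that $P\nmid tn$ for all integers $1\leq t\leq D$. The congruence $k(a-s)\equiv n\pmod P$ has $O((PK)^\e(1+K/D))$ solutions with $|k|\leq K$ and $|s|\leq P/D^2$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem, $ta\equiv v\pmod P$ for some $1\leq t\leq D$ and $|v|\leq P/D$. For any solution, the integer $k(v-ts)$ is congruent to $tn$, hence nonzero, and has absolute value at most $2KP/D$. It therefore takes $O(1+K/D)$ values, and the divisor bound finishes the proof.
\end{proof}

\begin{lemma}
\label{lem:bilinear}
Let $b\geq1$ and $q'$ be integers, and let $\RR$ be a set of primes in $[R,2R]$ not dividing $bq'$. For $|k|\leq K$, let $\lambda_k$ be integers. Let $\beta(r,k)$ be complex numbers supported on pairs with $r\in\RR$, $|k|\leq K$, and $k\lambda_k\equiv q'\pmod{br}$. For $0<|m|<M$ with $(m,b)=1$, put
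\[\BB_m\coloneqq\sum_{r_1,r_2}\sum_{k_1,k_2}\beta(r_1,k_1)\overline{\beta(r_2,k_2)}\rho_m(k_1,k_2)\omega_m(r_1,r_2)\,e\left(\frac{\lambda_{k_1}r_2\overline m}{br_1}+\frac{\lambda_{k_2}r_1\overline m}{br_2}\right),\]
where $\rho_m$ and $\omega_m$ are arbitrary functions bounded by $1$. Then
\[\sum_m|\BB_m|^2\ll(bRK)^\e M\mathcal N^2\|\beta\|_2^4.\]
\end{lemma}

\begin{proof}
We omit factors of $(bRK)^\e$ in this proof. We begin with a mean value estimate. Let $P=br$ or $P=brr'$, where $r,r'\in\RR$ are distinct. Let $z$ be coprime to $P/b$, let $M\leq L\leq4P/b$, and let $x_k$ be supported on those $|k|\leq K$ with $k\lambda_k\equiv q'\pmod P$. We claim that
\begin{equation}
\label{eqn:spacing}
\sum_m\sum_{|n|\leq L}\Bigg|\sum_kx_ke\left(\frac{z\lambda_kn\overline m}P\right)\Bigg|^2\ll LM\left(1+\frac K{(LM)^{1/2}}\right)\sum_k|x_k|^2.
\end{equation}
Insert $\Omega(n/L)$, open the square, and apply Poisson summation. Since $2|x_kx_{k'}|\leq|x_k|^2+|x_{k'}|^2$, it suffices to show that for each $k$ in the support, there are $O(M+K(M/L)^{1/2})$ pairs $(m,k')$, with $k'$ in the support, such that
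\[z(\lambda_k-\lambda_{k'})\equiv ms_0\pmod P\quad\text{for some }|s_0|\leq P/L.\]
If $s_0=0$, then $k'\equiv k\pmod{P/b}$, and there are $O(M(1+K/L))$ such pairs. If $s_0\neq0$, then $s\coloneqq ms_0$ satisfies $0<|s|\leq PM/L$ and $k'(z\lambda_k-s)\equiv zq'\pmod P$. Lemma \ref{lem:hyperbola} applies with $D=(L/M)^{1/2}$, since $D<P/b$ and $(zq',P/b)=1$. It leaves $O(1+K(M/L)^{1/2})$ pairs $(k',s)$, and $m$ divides $s$. This proves \eqref{eqn:spacing}.

Write $\beta(r,k)=\beta_k\gamma_k(r)$ with $\beta_k^2=\sum_r|\beta(r,k)|^2$, taking $\gamma_k=0$ if $\beta_k=0$. Then $\sum_r|\gamma_k(r)|^2\leq1$. We apply the Cauchy--Schwarz inequality in $k_1,k_2$, which removes $\rho_m$, and open the square. This gives
\begin{equation}
\label{eqn:twosided}
\sum_m|\BB_m|^2\leq\|\beta\|_2^4\sum_m\sum_{r_1,r_1',r_2,r_2'}|\Psi_m(r_1,r_1';r_2,r_2')|\,|\Psi_m'(r_2,r_2';r_1,r_1')|,
\end{equation}
where
\[\Psi_m(r,r';p,p')\coloneqq\sum_k\gamma_k(r)\overline{\gamma_k(r')}\,e\left(\frac{\lambda_kp\overline m}{br}-\frac{\lambda_kp'\overline m}{br'}\right)\]
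and $\Psi_m'$ is defined with $\overline{\gamma_k}$ in place of $\gamma_k$. We use \eqref{eqn:spacing} with $x_k=\gamma_k(r)\overline{\gamma_k(r')}$, for which $\sum_{r,r'}\sum_k|x_k|^2\ll K$. With $J\coloneqq1+K(RM)^{-1/2}$ and all primes running over $\RR$, we obtain
\begin{align}
\label{eqn:a}
\sum_m\sum_{r\neq r'}\sum_{p,p'}|\Psi_m(r,r';p,p')|^2&\ll MR^2K\left(1+\frac K{RM^{1/2}}\right)\ll M\mathcal N^2,\\
\label{eqn:b}
\sum_m\sum_{r\neq r'}\sum_p|\Psi_m(r,r';p,p)|^2&\ll MRKJ,\\
\label{eqn:c}
\sum_m\sum_r\sum_{p,p'}|\Psi_m(r,r;p,p')|^2&\ll MR^2KJ.
\end{align}
For \eqref{eqn:a}, we take $P=brr'$, $z=1$, $L=4R^2$, and $n=pr'-p'r$; each $n$ occurs $O(1)$ times. For \eqref{eqn:b}, we take $P=brr'$, $z=r'-r$, $L=2R$, and $n=p$. For \eqref{eqn:c}, we take $P=br$, $z=1$, $L=R$, and $n=p-p'$; each $n$ occurs $O(R)$ times. The same bounds hold for $\Psi_m'$.

We return to the sum in \eqref{eqn:twosided}. By the Cauchy--Schwarz inequality and \eqref{eqn:a}, the terms with $r_1\neq r_1'$ and $r_2\neq r_2'$ contribute $O(M\mathcal N^2)$. By \eqref{eqn:b} and \eqref{eqn:c}, the terms in which exactly one of these two pairs is equal contribute $O(MR^{3/2}KJ)=O(M\mathcal N^2)$. The remaining terms contribute $O(M(\sum_{r,k}|\gamma_k(r)|^2)^2)=O(MK^2)$, which is also acceptable.
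\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sieve}]
For each pair $(r,h)$, choose $k\equiv qh\pmod{br}$ with $|k|\leq K$. The integer $k$ determines $h$ modulo $r$, and it leaves at most $(b,q)$ possibilities for $h$ modulo $b$, which do not depend on $r$. At the cost of a factor $(b,q)$, we may therefore restrict to a set $\TT$ of pairs $(r,k)$ for which $\overline h\equiv\lambda_k\pmod{br}$, with integers $\lambda_k$ depending only on $k$. For $(r,k)\in\TT$ we have $k\lambda_k\equiv q\pmod{br}$, and for fixed $r$ the $\lambda_k$ are distinct units modulo $br$.

Put $N_1\coloneqq bR^2/M$. By duality, we must bound
\[\sum_{n\in\Z}\Omega\left(\frac n{N_1}\right)\Bigg|\sum_{(r,k)\in\TT}\beta(r,k)S(\lambda_k,n;br)\Bigg|^2\]
when $\|\beta\|_2=1$. We open the square and apply Poisson summation. In the terms with $r_1=r_2=r$, only the zero frequency survives, because $N_1\geq br/2$. These terms contribute
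\[N_1\widehat\Omega(0)\sum_r\sum_{x\in(\Z/br\Z)^\times}\Bigg|\sum_k\beta(r,k)e\left(\frac{\lambda_kx}{br}\right)\Bigg|^2\ll N_1bR=\frac{b^2R^3}M.\]
By the first part of Lemma \ref{lem:correlation}, the other terms contribute
\begin{equation}
\label{eqn:offdiagonal}
N_1\sum_{0<|m|<M}\sum_{r_1\neq r_2}\sum_{k_1,k_2}\beta(r_1,k_1)\overline{\beta(r_2,k_2)}\,\widehat\Omega\left(\frac{N_1m}{br_1r_2}\right)\mathfrak C(\lambda_{k_1},\lambda_{k_2},m;b).
\end{equation}
Here $(m,r_1r_2)=1$, as $M\leq R$.

We sort the $m$ according to $b_2\coloneqq(m,b/b^\square)$, and write $b_0\coloneqq b^\square b_2$ and $b_1\coloneqq b/b_0$. Then $b_1$ is squarefree and coprime to $b_0m$. By twisted multiplicativity,
\[\mathfrak C(\lambda_{k_1},\lambda_{k_2},m;b)=\mathfrak C(\lambda_{k_1}\overline{b_0}^2,\lambda_{k_2}\overline{b_0}^2,m\overline{b_0};b_1)\,\frac1{b_0}\sum_{n\bmod b_0}e\left(\frac{mn\overline{b_1r_1r_2}}{b_0}\right)\prod_{i=1}^2S(\lambda_{k_i}\overline{b_1r_i}^2,n;b_0).\]
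We evaluate the first factor by Lemma \ref{lem:correlation} and fix $n$ and the factorisation $b_1=jb'$. Put
\[\beta_n(r,k)\coloneqq\beta(r,k)S(\lambda_k\overline{b_1r}^2,n;b_0),\qquad\text{so that}\qquad\frac1{b_0}\sum_{n\bmod b_0}\|\beta_n\|_2^2\leq b_0.\]
By Weil's bound, the sum over $r_1,r_2,k_1,k_2$ is $O(b_1^{1/2+\e})$ times a form $\BB_m$ as in Lemma \ref{lem:bilinear}. In that lemma, $b$, $\beta$, $\lambda_k$, $q'$ are replaced by $b'$, $\beta_n$, $-\lambda_k\overline{b_0j}$, $-q\overline{b_0j}$, with inverses modulo $b'\prod_{r\in\RR}r$; none of these depends on $m$. The Kloosterman sum modulo $b'$ is absorbed into $\rho_m$. The factors depending only on $m,r_1,r_2$, including the condition $r_1\neq r_2$, are absorbed into $\omega_m$.

There are $O(M/b_2)$ values of $m$ with a given $b_2$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:bilinear}, their contribution to \eqref{eqn:offdiagonal} is
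\[\ll(bRK)^\e N_1b_1^{\frac12}b_0\left(\frac M{b_2}\right)^{\frac12}M^{\frac12}\mathcal N=(bRK)^\e(b^3b^\square)^{\frac12}R^2\mathcal N.\]
Summing over $b_2\mid b$ completes the proof.
\end{proof}

\section{Second Moment Bounds}

\begin{proof}[Proof of Theorem \ref{thm:additive}]
We use the parameters \eqref{eqn:parameters} and the sets $\RR$ and $\CC$ of Section \ref{sect:approx}, and we put $K\coloneqq2ZC\delta$. If $\|q\alpha\|\leq\delta$ and $|\alpha-h/c|\leq Z/N$ with $c\in\CC$, then $h\in\mathcal H(c)$, since $q/N\leq\delta$. Let $I$ be the integral to be bounded. By Proposition \ref{prop:cover},
\[I\preccurlyeq N^{\frac{12}{13}}+\frac1{HN}\sum_{c\in\CC}\sum_{h\in\mathcal H(c)}\sup_{|\beta|\leq Z/N}\left|\Sc\left(\frac hc+\beta\right)\right|^2.\]
No $c\in\CC$ divides $q$, so the double sum is empty unless $K\geq1$, which we now assume.

We apply Lemma \ref{lem:Voronoi}, in which $N'=16Z^4HC$, and write $c=dc'$. Reduction modulo $c'$ maps $\mathcal H(c)$ into $\mathcal H(c')$ with fibres of size at most $d$, and $\mathcal H(c')$ is stable under $h\mapsto-h$. Hence for some real $\tau$, with $a_{n,d}\coloneqq A_F(n,d)n^{-1/2+i\tau}$,
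\begin{equation}
\label{eqn:I}
I\preccurlyeq N^{\frac{12}{13}}+\frac1{HC}\sum_{d\leq C}\Theta_d,\qquad\Theta_d\coloneqq d\sum_{dc'\in\CC}\sum_{h\in\mathcal H(c')}\Bigg|\sum_{n\leq N'/d^2}a_{n,d}S(\overline h,n;c')\Bigg|^2.
\end{equation}
Put $E_d\coloneqq\sum_{n\leq N'/d^2}|a_{n,d}|^2$. Then $\sum_{d\leq C}E_d/d\preccurlyeq1$ by \eqref{eqn:RS}.

By orthogonality, the sum over $h$ for a single $c'$ is at most $c'(c'+N'/d^2)E_d\preccurlyeq HC^2E_d/d^2$. We use this bound for all $c'$ when $d\geq R$. When $d<R$, we use it for the $O(C/(dR))$ values of $c'$ that are divisible by the square of a prime in $\RR$. In either case, the contribution to $\Theta_d$ is
\[\preccurlyeq\frac{HC^3}R\,\frac{E_d}d=\frac{C^3}H\,\frac{E_d}d.\]

In the remaining terms, $c'=br$ with $r\in\RR$, $r\nmid b$, $(b,q)\leq Z$, and $C/(2ZdR)\leq b\leq C/(dR)$. We take $M\coloneqq H/(32Z^5)$, so that $1\leq M\leq R$ and $bR^2/M\geq N'/d^2$, and apply Proposition \ref{prop:sieve} for each $b$. Since $\sum_{b\leq B}(b^\square)^{1/2}\ll B\log2B$ for $B\geq1$, these terms contribute to $\Theta_d$ an amount
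\[\preccurlyeq\left(\frac{C^3}H+\frac{C^{5/2}\mathcal N}{R^{1/2}}\right)\frac{E_d}d.\]
Inserting both estimates into \eqref{eqn:I} and using $R=H^2$, we find that
\[I\preccurlyeq N^{\frac{12}{13}}+\frac{C^2}{H^2}+C^{\frac32}K^{\frac12}+\frac{C^{3/2}K}{H^{5/4}}\preccurlyeq N^{\frac{12}{13}}+\frac NH+HN\delta^{\frac12}+N^{\frac54}\delta.\]
As $H=Z^{6/13}N^{1/13}$ and $\eta$ may be taken arbitrarily small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:second}]
Put $Q\coloneqq qT$. On the critical line, $|L(s,F\otimes\psi)|$ is at most $O(q^\e)$ times the corresponding value for the primitive character inducing $\psi$. So it suffices to treat the primitive characters, for every modulus. By the approximate functional equation \cite[Theorem 5.3]{IK04}, a dyadic partition of unity, and Mellin inversion, it is then enough to prove that
\begin{equation}
\label{eqn:polynomial}
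\frac1N\sum_{\psi\bmod q}\ \int\limits_{|t|\leq TQ^\e}\Bigg|\sum_nA_F(1,n)\psi(n)n^{-it}V\left(\frac nN\right)\Bigg|^2dt\ll Q^{\frac{18}{13}+O(\e)}
\end{equation}
for a fixed $V$ and for $N\leq Q^{3/2+\e}$. We recall Gallagher's inequality \cite[Theorem 2]{Gal70}:
\[\sum_{\psi\bmod q}\int_{-Y}^Y\Big|\sum_nb_n\psi(n)n^{-it}\Big|^2dt\ll\sum_n(qY+n)|b_n|^2\qquad(Y\geq1).\]
Together with \eqref{eqn:RS}, it proves \eqref{eqn:polynomial} when $N\leq Q^{1+2\e}$.

For larger $N$, put $\delta\coloneqq Q^{1+2\e}/N$ and $\mathfrak A\coloneqq\{\alpha\in[0,1]:\|q\alpha\|\leq\delta\}$. Let $V_1\in C_c^\infty(0,\infty)$ equal $1$ on the support of $V$. The sum over $n$ in \eqref{eqn:polynomial} is
\[\int_0^1\Sc(\alpha)\sum_n\psi(n)n^{-it}V_1\left(\frac nN\right)e(-n\alpha)\,d\alpha.\]
For $\alpha\notin\mathfrak A$, the inner sum is negligible, by Poisson summation modulo $q$ and integration by parts. We may therefore replace $A_F(1,n)V(n/N)$ by $b_n\coloneqq V_1(n/N)\int_{\mathfrak A}\Sc(\alpha)e(-n\alpha)\,d\alpha$. By the inequalities of Gallagher and Bessel and by Theorem \ref{thm:additive}, the left-hand side of \eqref{eqn:polynomial} is
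\[\ll1+\int_{\mathfrak A}|\Sc(\alpha)|^2\,d\alpha\ll Q^{O(\e)}\left(N^{\frac{12}{13}}+N^{\frac{15}{26}}Q^{\frac12}+N^{\frac14}Q\right)\ll Q^{O(\e)}\left(Q^{\frac{18}{13}}+Q^{\frac{71}{52}}+Q^{\frac{11}8}\right).\]
The first term is the largest.
\end{proof}

\section{Proofs of Theorems \ref{thm:sub} and \ref{thm:first}}

From now on $F$ is selfdual. The next proposition collects what we need from \cite{GHLN24}.

\begin{proposition}[Ganguly--Humphries--Lin--Nunes]
\label{prop:GHLN}
Let $q=q_1q_2$ with $(q_1,q_2)=1$, and let $\chi_1$ be primitive modulo $q_1$. There are weights $\ZZ(\psi;t)$, for $\psi$ modulo $q$ and $t\in\R$, with the following properties.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item Suppose that $T$ is large and $T^\e\leq U\leq T^{1-\e}$, or that $1\leq U\leq T\ll1$. Then $(qT)^{-\e}\MM(T,U)$ is
\[\ll qTU+\frac Uq\sum_{\psi\bmod q}\int_{-\infty}^\infty\left|L\left(\frac12+it,F\otimes\psi\right)L\left(\frac12-it,\overline\psi\right)\ZZ(\psi;t)\right|\left(1+\frac{U|t|}T\right)^{-2}dt.\]
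\item For $q_3\mid q_2$, let $\mathfrak X(q_3)$ be the set of characters modulo $q$ whose component modulo $q_2$ has conductor $q_3$. For $Y\geq1$,
\[\sum_{\psi\in\mathfrak X(q_3)}\int_{-Y}^Y\left|L\left(\frac12-it,\overline\psi\right)\ZZ(\psi;t)\right|^2dt\ll\frac{q^3Y}{q_3^2}(qY)^\e.\]
\end{enumerate}
\end{proposition}

Part (1) is the spectral reciprocity formula \cite[Theorem 6.4]{GHLN24}, combined with the bounds for the test functions and their transforms in \cite[Lemmata 5.3, 8.2, and 8.4]{GHLN24} and the positivity argument in \cite[Section 10]{GHLN24}. Part (2) is \cite[Corollary 7.3 and Proposition 9.5]{GHLN24}.

\begin{proof}[Proof of Theorem \ref{thm:first}]
Put $q\coloneqq q_1q_2$. The characters in $\mathfrak X(q_3)$ are induced from characters modulo $q_1q_3$. By the Cauchy--Schwarz inequality, Theorem \ref{thm:second}, and Proposition \ref{prop:GHLN} (2),
\begin{multline*}
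\frac1q\sum_{\psi\bmod q}\int_{-Y}^Y\left|L\left(\frac12+it,F\otimes\psi\right)L\left(\frac12-it,\overline\psi\right)\ZZ(\psi;t)\right|dt\\
\ll\frac{(qY)^\e}q\sum_{q_3\mid q_2}(q_1q_3Y)^{\frac9{13}}\frac{q^{3/2}Y^{1/2}}{q_3}\ll(qY)^\e q_2^{\frac12}(q_1Y)^{\frac{31}{26}}.
\end{multline*}
Using this with $Y=2^jT/U$ for $j\geq0$ proves the theorem in the ranges of Proposition \ref{prop:GHLN} (1).

If $T$ is large and $U<T^\e$, we enlarge $U$ to $T^\e$. If $U>T^{1-\e}$, we cover $[0,2T]$ by a bounded interval and by $O(T^{2\e})$ intervals $[T'-U',T'+U']$ with $T'\leq2T$ and $U'=(T')^{1-\e}$. Each contributes $O((qT)^{O(\e)}(qT^2+q_1^{31/26}q_2^{1/2}T))$, which is acceptable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
We follow the deduction in \cite[Section 10]{GHLN24}. Write $\chi=\chi_1\chi_2$, where $\chi_1$ and $\chi_2$ have conductors $q_1$ and $q/q_1$. We apply Theorem \ref{thm:first} with
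\[q_2\coloneqq\left(\frac q{q_1}\right)^2,\qquad U\coloneqq\min\left\{T,\max\left\{1,\frac{q_1}q(qT)^{\frac5{31}}\right\}\right\}.\]
With $v\coloneqq Uq/q_1$, it gives $\MM(T,U)\ll(qT)^\e(qTv+(qT)^{31/26}v^{-5/26})$. The two terms agree at $v=(qT)^{5/31}$, and our $v$ is the point of $[q/q_1,qT/q_1]$ closest to this value. Hence
\[\MM(T,U)\ll(qT)^\e B(T),\qquad B(T)\coloneqq(qT)^{\frac{36}{31}}+\frac{q^2T}{q_1}+qTq_1^{\frac5{26}}.\]

For $f$ as in parts (2) and (3), the newform $f\otimes\overline{\chi_1}$ has nebentypus $\overline{\chi_1}^2$ and level dividing $q_1q_2$, so it occurs in $\MM(T,U)$. Nonnegativity and the bound $L(1,\ad f)\ll(qT)^\e$ \cite{Li10} give \eqref{eqn:precise}.

For part (1), we keep the pair with $\psi_1=\chi_2$ and with $\psi_2$ inducing $\overline{\chi_2}\,\overline{\chi_1}^2$. Since $L(1+2it,\psi_1\overline{\psi_2})\ll(q(|t|+1))^\e(1+|t|^{-1})$, we obtain for every $T\geq1$ that
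\[\int\limits_{T-1\leq|t|\leq T+1}\left|L\left(\frac12+it,F\otimes\chi\right)\right|^2\frac{t^2}{1+t^2}\,dt\ll(qT)^\e B(T).\]
Let $s_0=1/2+\e+it$. We apply Cauchy's formula in the strip $1/2\leq\Re(s)\leq2$ to
\[L(s,F\otimes\chi)\,\frac{s-1/2}{s+1/2}\,e^{(s-s_0)^2}.\]
This gives $L(s_0,F\otimes\chi)\ll(q(|t|+1))^{O(\e)}B(|t|+1)^{1/2}$ for all $t\in\R$. The functional equation gives the same bound on the line $\Re(s)=1/2-\e$, and the Phragm\'en--Lindel\"of principle then gives it on the critical line. This proves \eqref{eqn:precise}. Finally, $B(T)\ll(qT)^{31/26}$ when $q_1=q$.
\end{proof}

\end{document}
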